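\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\hs}[1]{\|#1\|_{\mathrm{HS}}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Singular continuous spectrum and absence of diffusion\\ in the Anderson model with dipolar hopping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a quantum particle on $\Z^d$, $d\ge2$, in a strong random potential, with hopping amplitudes that decay like $|x|^{-d}$ and have zero angular mean. The main example is the dipolar interaction in three dimensions, the borderline case of Anderson's localization argument. For a Gaussian potential we prove that the whole spectrum is almost surely singular continuous. For a uniformly distributed potential the same holds outside bounded neighbourhoods of the band edges. We also show that a wave packet spreads no faster than $t^{1/d}$, up to logarithms. The proof rests on a bound for the averaged resolvent which involves only the operator norm of the hopping.
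\end{abstract}

\section{Introduction and main result}

This paper concerns a particle on the lattice $\Z^d$, $d\ge2$, whose Hamiltonian on $\ell^2(\Z^d)$ is
\begin{equation}\label{H}
(H\psi)(x)=\sum_{y\ne x}T(x-y)\psi(y)+V_x\psi(x),\qquad T(x)=\frac{\Omega(x/|x|_2)}{|x|_2^{\,d}} .
\end{equation}
Here $|\cdot|_2$ is the Euclidean norm, and $\Omega\not\equiv0$ is a smooth, real, even function on the unit sphere with zero mean. The dipolar interaction corresponds to $d=3$ and $\Omega=1-3\cos^2\theta$. The $V_x$ are independent and have a common density $\rho$, which we take to be continuous almost everywhere. Convolution with $T$ is bounded (Lemma \ref{symbol}), so $H$ is selfadjoint on the domain of $V$.

If $\rho$ has width $\lambda$, the sites $0$ and $x$ are in resonance with probability of order $|T(x)|/\lambda$. Every dyadic shell around the origin therefore contains about $1/\lambda$ resonant sites, and their total number is infinite however large $\lambda$ is. Anderson \cite{A} singled out the $|x|^{-3}$ law as the point at which his argument for localization stops. The divergence does not mean that the system is a metal. By a real space renormalization, Levitov \cite{L1,L2} predicted that the states are critical, that is, neither localized nor extended; see also \cite{MF,EM,DA}. Our purpose is to prove this prediction at the level of the spectral type.

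Let $I\subset\R$ be an open interval, possibly unbounded. We say that $\rho$ is \emph{$(M,\delta)$-analytic over $I$} if there is a complex measure $\mu$ on $\{\Im v\le0\}$, of total variation at most $M$ and with $\dist(\operatorname{supp}\mu,I)\ge\delta$, such that
\begin{equation}\label{deform}
\int F(v)\rho(v)\,dv=\int F\,d\mu
\end{equation}
for all rational functions $F$ that are bounded on $\{\Im v\le0\}$. In the examples $\mu$ comes from a deformation of the integration contour, and large $\delta$ means strong disorder.

\begin{theorem}\label{main}
For every $M$ there is $\delta_*=\delta_*(d,\Omega,M)$ with the following property. If $\rho$ is $(M,\delta)$-analytic over $I$ with $\delta\ge\delta_*$, then almost surely $H$ has no absolutely continuous spectrum and no eigenvalues in $I$.
\end{theorem}

\begin{remark}
Let $\delta_*=\delta_*(d,\Omega,2)$.

(i) If $V_x$ is Gaussian with standard deviation $\lambda\ge\delta_*$, the contour $\R-i\lambda$ gives total variation $e^{1/2}$. Hence the spectrum is purely singular continuous on all of $\R$.

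(ii) If $V_x$ is uniform on $[-\lambda,\lambda]$ with $\lambda>\delta_*$, we use the other three sides of the rectangle of height $\delta_*$ below this segment. The spectrum is then purely singular continuous in $(-\lambda+\delta_*,\lambda-\delta_*)$. This interval carries a fraction $1-O(1/\lambda)$ of the states.

(iii) If $\rho=\lambda^{-1}\rho_0(\cdot/\lambda)$ and $\rho_0$ is real analytic near $[a,b]$, the theorem applies to $I=(\lambda a,\lambda b)$ for all large $\lambda$.

The spectrum of $H$ contains $\operatorname{supp}\rho$ almost surely, by the usual Weyl sequences and the fact that $0$ lies in the spectrum of $T$.
\end{remark}

The same estimates control the dynamics. From now on $|x|$ is the maximum norm, $e_x$ is the unit vector at $x$, and $1_X$ is multiplication by the indicator function of $X$.

\begin{theorem}\label{dyn}
There is $\gamma=\gamma(d)$ such that, under the hypotheses of Theorem \ref{main}, for all $\varphi\in C_c^\infty(I)$, $t\ge2$ and $R\ge1$,
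\[
\frac2t\int_0^\infty e^{-2t'/t}\;\E\big\|1_{\{|x|>R\}}\,e^{-it'H}\varphi(H)e_0\big\|^2\,dt'\le C_\varphi\,\frac{t\,(\log t)^\gamma}{R^d}.
\]
\end{theorem}

For $d\ge3$ the averaged mean square displacement is thus at most $t^{2/d}$ times a power of $\log t$, and the diffusion constant is zero. The spreading law $t^{1/d}$ is the one expected at an Anderson transition \cite{EM}.

Some comments on earlier work are in order. Aizenman and Molchanov \cite{AM} proved localization at strong disorder when $\sum|T(x)|^s<\infty$ for some $s<1$, which covers all powers $|x|^{-a}$ with $a>d$. Further results on pure point spectrum for long range hopping are in \cite{JM} and in the recent papers of Jiang and Shi \cite{JS1,JS2}. To our knowledge the spectral type of \eqref{H} with Gaussian or uniform disorder had not been determined. The zero mean condition matters, because isotropic hopping is expected to be screened and to give localized states \cite{BM,DK}.

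We do not treat densities that are nowhere analytic, nor the band edges in example (ii), and we do not compute multifractal exponents.

\section{Line of the proof}

We first fix the notation and record some elementary facts. Then we describe the argument.

We write $z=E+i\eta$ with $\eta>0$, and $G=G(z)=(H-z)^{-1}$. Unless stated otherwise, $E\in I$, $\delta\ge\delta_*$, and the constants $C,c>0$ depend only on $d,\Omega,M$. The threshold $\delta_*\ge1$ is increased finitely many times. We set $s=1/50$.

Fix a smooth radial function $\chi$ equal to $1$ for $|x|_2\le\frac12$ and to $0$ for $|x|_2\ge1$. For $\ell>0$ put
\[
T^\ell(x)=T(x)\chi(x/\ell),\qquad W_\ell=T-T^\ell,\qquad G^\ell=(T^\ell+V-z)^{-1},
\]
with $T(0)=0$. Thus $T^\ell=0$ for $\ell\le1$. For $\Lambda\subset\Z^d$, we denote by $G^\ell_\Lambda$ the resolvent of the restriction of $T^\ell+V$ to $\ell^2(\Lambda)$, extended by zero. It converges strongly to $G^\ell$ as $\Lambda\uparrow\Z^d$. All these resolvents are symmetric matrices.

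\begin{lemma}\label{symbol}
For all $N$, $\ell>0$ and $k\in[-\pi,\pi]^d$,
\begin{equation}\label{sym}
|\widehat W_\ell(k)|\le C_N(1+\ell|k|)^{-N}.
\end{equation}
In particular $\|T\|+\|T^\ell\|\le C$ and $\int(|\widehat W_\ell|+|\widehat W_\ell|^2)\,dk\le C\ell^{-d}$. Moreover, for all $E\in\R$ and $\eta\le1$,
\begin{equation}\label{CT}
\|1_XG^\ell1_Y\|\le2\eta^{-1}e^{-c\eta\dist(X,Y)/\ell}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\ell\ge1$. For $a\ge1$ the kernel of $T^{2a}-T^a$ is $a^{-d}\phi(x/a)$, with a fixed $\phi\in C_c^\infty(\R^d)$ of zero integral. By Poisson summation its symbol is bounded by $C_N\big(\min\{a|k|,(a|k|)^{-N}\}+a^{-N}\big)$. Summing over $a=2^n\ell$, $n\ge0$, gives \eqref{sym}.

The bound \eqref{CT} is the Combes--Thomas estimate \cite{CT}. If $h$ is bounded and has Lipschitz constant $c\eta/\ell$ with $c$ small, Schur's test gives
\[
\|e^hT^\ell e^{-h}-T^\ell\|\le Cc\,\eta\,\ell^{-1}\sum_{0<|x|<\ell}|x|^{1-d}\le\eta/2 .
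\]
Hence $\|e^hG^\ell e^{-h}\|\le2/\eta$, which implies \eqref{CT}.
\end{proof}

\begin{remark}
For a translation covariant random operator $Z$ we define
\[
N(Z)^2=\E\|Ze_0\|^2,\qquad N_R(Z)^2=\E\|1_{\{|x|>R\}}Ze_0\|^2 .
\]
Stationarity gives $N(Z^*)=N(Z)$. If operator norms are understood as essential suprema, then for $R\ge1$
\begin{equation}\label{prod}
N(XZY)\le\|X\|\,N(Z)\,\|Y\|,\qquad N_{4R}(ZZ')\le C\big(N_R(Z)\|Z'\|+\|Z\|N_R(Z')\big).
\end{equation}
For the second inequality, start from $R^dN_{4R}(ZZ')^2\le\E\hs{1_{\{|x|>3R\}}ZZ'1_{\{|x|\le R\}}}^2$ and insert $1_{\{|x|\le2R\}}+1_{\{|x|>2R\}}$ between $Z$ and $Z'$.
\end{remark}

\begin{remark}
For $x\ne0$ let $G_2$ be the $2\times2$ block of $G$ on $\{0,x\}$. The Schur complement formula gives
\begin{equation}\label{schur}
G_2=\big(\operatorname{diag}(V_0,V_x)-\Sigma(z)\big)^{-1},\qquad \Sigma(z)=z-T_2+\int\frac{d\nu(u)}{u-z}.
\end{equation}
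Here $T_2$ is the block of $T$, and $\nu$ is a finite measure with values in the real nonnegative matrices, of mass at most $\|T\|^2$. The matrix $\Sigma$ does not depend on $V_0,V_x$. We call its off-diagonal entry $\tau_x$, so that
\begin{equation}\label{tau}
G(0,x)=\frac{\tau_x}{(V_0-\Sigma_{00})(V_x-\Sigma_{xx})-\tau_x^2}=\tau_x\det G_2 .
\end{equation}
\end{remark}

As in Levitov's renormalization, we switch on the hopping one scale at a time. By \eqref{sym}, hops of length about $\ell$ have trace norm of order one in a cube of side $\ell$. They see a wave function only through its charge and a few other multipoles in each such cube, and these are pairings with \emph{deterministic} vectors. We therefore need to bound $\langle f,Gg\rangle$ for vectors spread over arbitrarily many sites, with constants depending only on their $\ell^2$ norms. Averaging over one site at a time, as in \cite{W,AM}, does not give such a bound.

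We prove it in Section \ref{apriori}. In Section \ref{trunc} we deduce that $T^\ell+V$ is localized on the scale $\ell$, with a disorder threshold independent of $\ell$. In Section \ref{tails} we restore the long hops and prove Theorem \ref{dyn}. Section \ref{proof} contains the two halves of Theorem \ref{main}.

\section{A priori estimates}\label{apriori}

The next lemma is the key estimate. For Cauchy disorder it follows from Lloyd's exact formula \cite{Ll}. The contour deformation goes back to \cite{ET,CFS}, where it is combined with a sum over paths whose convergence depends on $\sum|T(x)|$. We replace that sum by a Neumann series on a tensor product, similar to the augmented space of \cite{Mo}. The scalar product is changed so that integration against the complex measure has norm one.

\begin{lemma}\label{mean}
Let $\Lambda\subset\Z^d$, and let $H_0$ be a deterministic operator on $\ell^2(\Lambda)$ with $\Im H_0\le0$ and $\|H_0\|\le\delta/(10M)$. Then
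\[
\big\|\E\,(H_0+V-z)^{-1}\big\|\le10M/\delta .
\]
\end{lemma}

\begin{proof}
By strong convergence it suffices to treat finite $\Lambda$. The entries of $(H_0+v-z)^{-1}$ are rational in each $v_x$, and are bounded by $1/\eta$ when all $\Im v_x\le0$. We apply \eqref{deform} in each variable. Since $|v_x-z|\ge\delta$ on $\operatorname{supp}\mu$, we obtain
\begin{equation}\label{series}
\E\langle f,(H_0+V-z)^{-1}g\rangle=\sum_{n\ge0}(-1)^n\int\langle f,r(H_0r)^ng\rangle\,d\mu^{\otimes\Lambda}(v),\qquad r=(v-z)^{-1}.
\end{equation}
Note that $\mu(1)=1$, so $M\ge1$. Let $\|\cdot\|_0$ be the $L^2$ norm for the probability measure proportional to $|\mu|$. Let $\mathfrak h$ be this $L^2$ space with the new Hilbert norm
\[
\|h\|_{\mathfrak h}^2=|\mu(h)|^2+\|h-\mu(h)\|_0^2,\qquad \mu(h)=\int h\,d\mu .
\]
Then
\[
\|1\|_{\mathfrak h}=1,\qquad\langle1,h\rangle_{\mathfrak h}=\mu(h),\qquad 2^{-1/2}\|h\|_0\le\|h\|_{\mathfrak h}\le3M\|h\|_0 .
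\]
Hence multiplication by $(v-z)^{-1}$ has norm at most $5M/\delta$ on $\mathfrak h$.

We regard $\ell^2(\Lambda)\otimes\mathfrak h^{\otimes\Lambda}$ as a space of $\ell^2(\Lambda)$-valued functions of $v$. On this space, multiplication by $r$ is an orthogonal direct sum over $x\in\Lambda$ of operators that act on the single tensor factor $x$. Its norm is therefore at most $5M/\delta$. The operator $H_0\otimes\mathrm{Id}$ has norm $\|H_0\|$. The $n$-th integral in \eqref{series} is the matrix element of $r((H_0\otimes\mathrm{Id})r)^n$ between $f\otimes1^{\otimes\Lambda}$ and $g\otimes1^{\otimes\Lambda}$. These vectors have norms $\|f\|$ and $\|g\|$. The integral is thus bounded by $2^{-n}(5M/\delta)\|f\|\|g\|$, and we sum over $n$.
\end{proof}

We now pass to fractional moments. Bounds of the form \eqref{HS}, with an average over a single coupling constant, were used in \cite{AE}.

\begin{lemma}\label{frac}
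Let $0<q\le\frac12$, and let $A,B$ be deterministic Hilbert--Schmidt operators.

\emph{(a)} Suppose that a random operator $Z$ satisfies $\E|\langle f,Zg\rangle|^q\le b$ for all unit vectors $f\in\operatorname{Ran}A^*$ and $g\in\operatorname{Ran}B$. Then $\E\hs{AZB}^q\le C_q\,b\,\hs A^q\hs B^q$.

\emph{(b)} For $Z=G$, and for $Z=G^\ell_\Lambda$ with any $\ell$ and $\Lambda$,
\begin{align}
\eta\,\E\|Zf\|^2=\E\Im\langle f,Zf\rangle&\le C\|f\|^2,\label{ward}\\
\E\hs{AZB}^q&\le C_q\,\delta^{-q}\hs A^q\hs B^q.\label{HS}
\end{align}
\end{lemma}

\begin{proof}
(a) By monotone convergence we may take $A,B$ of finite rank. Let $\xi,\xi'$ be independent standard Gaussian vectors. The Kahane--Khintchine inequality, applied twice, gives
\[
\hs{AZB}^q\le C_q\,\E_{\xi,\xi'}|\langle A^*\xi,ZB\xi'\rangle|^q .
\]
Average first over $Z$, and then use $\E\|A^*\xi\|^q\le\hs A^q$ and $\E\|B\xi'\|^q\le\hs B^q$.

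(b) We take $\delta_*$ so large that $\|T\|,\|T^\ell\|\le\delta/(20M)$. Then \eqref{ward} follows from Lemma \ref{mean}. Let $\|f\|=1$, $F=\langle f,Zf\rangle$ and $t\ge20M/\delta$. Adding $-it^{-1}|f\rangle\langle f|$ to the hopping changes $F$ into $F'=tF/(t-iF)$, and
\[
\Im F'=t\,\frac{t\Im F+|F|^2}{|t-iF|^2}\ge\frac t4\,1_{\{|F|\ge t\}} .
\]
Lemma \ref{mean} applies to the perturbed operator and gives $\PP(|F|\ge t)\le40M/(\delta t)$. For smaller $t$ this inequality is trivial. Hence $\E|F|^q\le C\delta^{-q}$. Polarization and (a) give \eqref{HS}.
\end{proof}

\section{Truncated hopping}\label{trunc}

Here we show that $G^\ell$ decays on the scale $\ell$, with no prefactor that grows with $\ell$.

\begin{proposition}\label{decay}
There is an absolute constant $\alpha\in(0,1)$ such that the following holds. Let $\dist(X,Y)>R$, and suppose that $X$ or $Y$ has diameter at most $R$. If $A=A1_X$ and $B=1_YB$ are deterministic, then for all $\ell>0$
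\begin{equation}\label{dec}
\E\hs{AG^\ell B}^s\le C\delta^{-s/2}e^{-(R/\ell)^\alpha}\hs A^s\hs B^s .
\end{equation}
\end{proposition}

The proof is a multiscale argument in the spirit of \cite{FS,vDK,AS}. The usual geometric resolvent inequality would lose a power of $\ell$ at each boundary. We avoid this loss by an additional induction on the range of the hopping.

For $n\ge0$ define
\[
\varepsilon(\ell,n)=\sup\E\big|\langle f,(G^\ell_\Lambda-G^\ell_{\Lambda'})g\rangle\big|^s .
\]
The supremum is over $z$, unit vectors $f,g$ and sets $\Lambda,\Lambda'$ subject to three conditions:
\begin{itemize}
\item $\operatorname{supp}f$ has diameter at most $40^n\ell$;
\item $\Lambda$ and $\Lambda'$ coincide within distance $40^n\ell$ of $\operatorname{supp}f$;
\item $\Lambda\cup\Lambda'$ lies in a cube of side $40^{2n+2}\ell$.
\end{itemize}

\begin{lemma}\label{step}
For $\ell>1$ and $n\ge0$,
\[
\varepsilon(\ell,n+1)\le C^{n+1}\Big(\varepsilon(\ell,n)^{27/20}+\varepsilon(40^{-7}\ell,n+7)^{9/20}\Big).
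\]
\end{lemma}

\begin{proof}
Take $f,g,\Lambda,\Lambda'$ as in the definition of $\varepsilon(\ell,n+1)$, and let $Q$ be the cube containing $\Lambda\cup\Lambda'$. Put
\[
\ell_0=40^{-7}\ell,\qquad R=40^n\ell=40^{n+7}\ell_0,\qquad W=T^\ell-T^{\ell_0}.
\]
In this proof we write $G_S=G_S^\ell$, $G^0_S=G_S^{\ell_0}$ and $u=(G_\Lambda-G_{\Lambda'})g$.

Define $B:\ell^2\to\ell^2\oplus\mathbb C^2$ by
\[
B\psi=\big(|W|^{1/2}1_Q\psi,\ \langle f,\psi\rangle,\ \langle g,\psi\rangle\big).
\]
Then $1_QW1_Q=B^*JB$ with $\|J\|\le1$, and $g$ is the image of a unit vector under $B^*$. By \eqref{sym}, $\hs B^2\le2+C|Q|\ell_0^{-d}\le C^{n+1}$. For $0\le k\le35$ introduce the layers
\[
A_k=\{x\in\Lambda:\ kR\le\dist(x,\operatorname{supp}f)<(k+1)R\},\qquad B_k=B1_{A_k},\qquad m_k=\|B_ku\| .
\]
The layers are the same for $\Lambda'$, and $W$ connects only equal or adjacent layers. Since $|\langle f,u\rangle|\le m_0$, we have to estimate $m_0$.

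We use the sets $S=A_p\cup\dots\cup A_q$ with $0\le p<q\le33$. The \emph{ends} of $S$ are $q$ and, if $p>0$, also $p$. The other indices in $[p,q]$ are \emph{interior}. For interior $k$, the sets $S,\Lambda,\Lambda'$ coincide within distance $R$ of $A_k$.

Let $X$ be $1$ plus the sum of the norms $\|B'ZB''^*\|$, where $B',B''\in\{B,B_0,\dots,B_{35}\}$ and $Z$ runs over $G_\Lambda$, $G_{\Lambda'}$ and all $G_S$, $G^0_S$. In particular $m_k\le X$. Let $\vartheta$ be the sum, over all $S$, of
\[
\|B_k(G^0_\Lambda-G^0_S)B^*\|+\|B_k(G^0_{\Lambda'}-G^0_S)B^*\|\quad(k\text{ interior}),\qquad \|B_kG_S^0B_l^*\|\quad(|k-l|\ge2).
\]

\emph{A deterministic inequality.} Fix $S$ and set
\begin{equation}\label{b1}
b=1_Su+G^0_SWu .
\end{equation}
Since $G_\Lambda g=G^0_\Lambda(g-WG_\Lambda g)$, and similarly for $\Lambda'$,
\begin{equation}\label{b2}
b=1_S(G^0_\Lambda-G^0_S)(g-WG_\Lambda g)-1_S(G^0_{\Lambda'}-G^0_S)(g-WG_{\Lambda'}g).
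\end{equation}
Applying $1-G_SW$ to \eqref{b1} and using $(1-G_SW)G_S^0=G_S$, we also get
\begin{equation}\label{b3}
1_Su=b-G_SWb-G_SW1_{S^c}u .
\end{equation}
Let $\bar m_j=\max_{|l-j|\le2}m_l$. For interior $k$, \eqref{b2} gives $\|B_kb\|\le CX\vartheta$. In \eqref{b1} and \eqref{b3} we expand $W$ into the blocks $B_l^*JB_{l'}$ with $|l-l'|\le1$. For an end $j$, \eqref{b1} then gives $\|B_jb\|\le CX(\bar m_j+\vartheta)$. Inserting both bounds in \eqref{b3}, we find for interior $k$
\begin{equation}\label{gri}
m_k\le CX\sum_{j\text{ end}}\ \sum_{|l-j|\le1}\|B_kG_SB_l^*\|\,\bar m_j+CX^2\vartheta .
\end{equation}

Put $M_j=\max_{k\le j+2}m_k$ and let $j\in\{6,17,28\}$. With $S=A_0\cup\dots\cup A_j$, \eqref{gri} gives $M_j\le CX^2(\bar m_j+\vartheta)$. With $S=S_j:=A_{j-5}\cup\dots\cup A_{j+5}$ it gives
\[
\bar m_j\le CXa_jM_{j+5}+CX^2\vartheta,\qquad a_j:=\max_{|k-l|\ge2}\|B_kG_{S_j}B_l^*\|\le X .
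\]
Hence $M_j\le CX^3a_jM_{j+5}+CX^4\vartheta$. Since $M_j$ increases with $j$, three applications yield
\begin{equation}\label{three}
|\langle f,u\rangle|\le CX^{10}a_6\,a_{17}\,a_{28}+CX^{12}\vartheta .
\end{equation}

\emph{Taking expectations.} The sets $S_6,S_{17},S_{28}$ are disjoint, so $a_6,a_{17},a_{28}$ are independent. By \eqref{HS}, the moments of $X$, $\vartheta$ and $a_j$ of order at most $\frac12$ are bounded by $C^{n+1}$.

If $|k-l|\ge2$, then $B_kG_SB_l^*=B_k(G_S-G_{S'})B_l^*$, where $S'$ is the part of $S$ within distance $R$ of $A_k$. The same holds for $G^0$. Each layer is a union of at most $C$ sets of diameter at most $R$. Each $S_j$ has diameter at most $110R\le40^{2n+2}\ell$, and $Q$ has side less than $40^{2(n+7)+2}\ell_0$. Lemma \ref{frac}(a) therefore gives
\[
\E a_j^s\le C^{n+1}\varepsilon(\ell,n),\qquad\E\vartheta^s\le C^{n+1}\varepsilon(\ell_0,n+7).
\]
By \eqref{three}, the Cauchy--Schwarz inequality and independence,
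\[
\E|\langle f,u\rangle|^s\le C(\E X^{24s})^{1/2}\Big(\prod_j(\E a_j^{2s})^{1/2}+(\E\vartheta^{2s})^{1/2}\Big).
\]
We conclude by applying H\"older's inequality $\E Y^{2s}\le(\E Y^s)^{9/10}(\E Y^{11s})^{1/10}$ to $Y=a_j$ and $Y=\vartheta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{decay}]
By \eqref{HS}, $\varepsilon(\ell,0)\le\varepsilon_0:=C\delta^{-s}$ for all $\ell$. We claim that, for $\delta_*$ large,
\begin{equation}\label{ind}
\varepsilon(\ell,n)\le\varepsilon_0^{(6/5)^n}\qquad\text{for all }\ell,n .
\end{equation}
For $\ell\le1$ the resolvents are diagonal and $\varepsilon(\ell,n)=0$. Suppose that \eqref{ind} holds for $40^{-7}\ell$ and all $n$, and argue by induction on $n$. Both $\frac{27}{20}$ and $\frac9{20}(\frac65)^7$ exceed $\frac43$. Lemma \ref{step} thus gives
\[
\varepsilon(\ell,n+1)\le2C^{n+1}\varepsilon_0^{\frac43(6/5)^n}\le\varepsilon_0^{(6/5)^{n+1}},
\]
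provided $\varepsilon_0$ is below a constant independent of $n$ and $\ell$. This proves \eqref{ind}.

If $R<\ell$, \eqref{dec} follows from \eqref{HS}. Otherwise choose $n$ with $40^n\ell\le R<40^{n+1}\ell$. By the symmetry of $G^\ell$, and after cutting the smaller set into at most $C$ pieces, we may assume that $X$ has diameter at most $40^n\ell$. Let $\Lambda_m$ be the set of sites within distance $40^m\ell$ of $X$. For unit vectors $f\in\ell^2(X)$ and $g\in\ell^2(Y)$ we have $G^\ell_{\Lambda_n}g=0$, hence
\[
\E|\langle f,G^\ell g\rangle|^s\le\sum_{m\ge n}\E|\langle f,(G^\ell_{\Lambda_{m+1}}-G^\ell_{\Lambda_m})g\rangle|^s\le C\varepsilon_0^{(6/5)^n}.
\]
With $\alpha=\log(6/5)/\log40$ and $\varepsilon_0$ small, the right side is at most $C\varepsilon_0^{1/2}e^{-(R/\ell)^\alpha}$. Lemma \ref{frac}(a) completes the proof.
\end{proof}

\section{Tails of the Green function}\label{tails}

We now return to the full operator. For the absence of eigenvalues it is essential that the logarithm in the next estimate involves $\eta$ and not $R$.

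\begin{proposition}\label{tail}
Let $\gamma=d/\alpha$, $R\ge1$ and $\eta\le\frac12$. Then
\begin{align}
N_R(G)^2&\le C\eta^{-2}|\log\eta|^\gamma R^{-d}&&(E\in I),\label{fine}\\
N_R(G)^2&\le C\eta^{-C}R^{-d}&&(E\in\R).\label{crude}
\end{align}
\end{proposition}

We treat the long and the short hops in two separate lemmas.

\begin{lemma}\label{long}
For all $\ell>0$ we have $\eta^2N(G-G^\ell)^2\le C\ell^{-d}$.
\end{lemma}

\begin{lemma}\label{short}
If $\ell\le R$ is a power of $2$ and $\eta\le\frac12$, then $N_R(G^\ell)\le C\eta^{-C}R^{-d/2}e^{-c(R/\ell)^\alpha}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{long}]
The operator $Z=\eta(G^\ell-G)$ has norm at most $2$. It factors as $Z=XY$, with
\[
X=\eta^{1/2}G|W_\ell|^{1/2},\qquad Y=\eta^{1/2}\operatorname{sgn}(W_\ell)|W_\ell|^{1/2}G^\ell .
\]
By \eqref{ward} and \eqref{sym}, both $N(X)^2$ and $N(Y^*)^2$ are at most $C\||W_\ell|^{1/2}e_0\|^2\le C\ell^{-d}$. By \eqref{prod},
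\[
N(Z)^2=\E\langle X^*Ze_0,Ye_0\rangle\le2N(X)N(Y)\le C\ell^{-d}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{short}]
We may assume $\ell\ge2$. We first show that, for cubes $Q,Q'$ of side $\ell$ at distance $r\ell$,
\begin{equation}\label{op}
\E\|1_QG^\ell1_{Q'}\|^4\le C\eta^{-C}e^{-cr^\alpha}.
\end{equation}
This is trivial for $r\le10$. Otherwise put $G'=G^{\eta\ell}$ and $W=T^\ell-T^{\eta\ell}$, and write
\[
G^\ell=G'-G'(W-WG^\ell W)G' .
\]
Let $U,U'$ be the $r\ell/4$-neighbourhoods of $Q,Q'$. Since $1_UW1_{U'}=0$, the bound \eqref{CT} for $G'$ gives
\[
\|1_QG^\ell1_{Q'}\|\le C\eta^{-3}e^{-cr}+\eta^{-2}\hs{1_UWG^\ell W1_{U'}} .
\]
The squared Hilbert--Schmidt norms of $1_UW$ and $W1_{U'}$ are at most $C(r/\eta)^d$. Their supports have diameter at most $r\ell$ and are more than $r\ell/4$ apart. After a subdivision, Proposition \ref{decay} bounds the moment of order $s$ of the right side by $C\eta^{-C}e^{-cr^\alpha}$. Since $\|G^\ell\|\le1/\eta$, \eqref{op} follows.

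Next let $Z_\ell=G^{\ell/2}-G^\ell=G^\ell(T^\ell-T^{\ell/2})G^{\ell/2}$, and tile $\Z^d$ by cubes of side $\ell$. Each block $1_P(T^\ell-T^{\ell/2})1_{P'}$ has Hilbert--Schmidt norm at most $C$. It vanishes unless $P,P'$ are equal or adjacent, which we write as $P\sim P'$. Therefore
\[
\hs{1_QZ_\ell1_{Q'}}\le C\sum_{P\sim P'}\|1_QG^\ell1_P\|\,\|1_{P'}G^{\ell/2}1_{Q'}\| .
\]
By \eqref{op} and the Cauchy--Schwarz inequality, the second moment of the left side is at most $C\eta^{-C}e^{-c(\dist(Q,Q')/\ell)^\alpha}$. Stationarity now gives
\[
\ell^dN_R(Z_\ell)^2\le\sum_{Q:\ \dist(Q,Q')\ge R-2\ell}\E\hs{1_QZ_\ell1_{Q'}}^2\le C\eta^{-C}e^{-c(R/\ell)^\alpha}.
\]
Finally $G^1$ is diagonal, so $N_R(G^\ell)\le N_R(Z_\ell)+N_R(Z_{\ell/2})+\dots+N_R(Z_2)$. The claim follows on summing.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tail}]
Choose a power $\ell$ of $2$ with $C_1|\log\eta|^{1/\alpha}\le R/\ell<2C_1|\log\eta|^{1/\alpha}$, where $C_1$ is large. The two lemmas then give \eqref{fine}.

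For \eqref{crude} take $R/2<\ell\le R$. By \eqref{prod}, $N(G-G^\ell)\le\eta^{-2}N(W_\ell)\le C\eta^{-2}R^{-d/2}$. To bound $N_R(G^\ell)$, repeat the second part of the last proof with \eqref{CT} in place of \eqref{op}. Each summation then costs only a power of $1/\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dyn}]
We may assume $R\ge4$. We pass to resolvents as in \cite{GK}. By Plancherel's theorem the left side equals
\[
\frac\eta\pi\int_\R N_R\big(G(E+i\eta)\varphi(H)\big)^2\,dE,\qquad\eta=1/t .
\]
Let $\phi$ be smooth and supported in $\operatorname{supp}\varphi$. The Helffer--Sj\"ostrand formula and \eqref{crude} give $N_R(\phi(H))\le C_\varphi\|\phi\|_{C^m}R^{-d/2}$ for some fixed $m$.

Let $I'\subset I$ be a compact interval with $\operatorname{supp}\varphi$ in its interior. For $E\notin I'$ we take $\phi(u)=\varphi(u)/(u-z)$, and the integrand is at most $C_\varphi(1+E^2)^{-1}R^{-d}$. For $E\in I'$ we take $\phi=\varphi$ and use \eqref{prod} and \eqref{fine}. The integrand is then at most $C_\varphi\eta^{-2}|\log\eta|^\gamma R^{-d}$. Integration over $E$ gives the theorem.
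\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

We first exclude absolutely continuous spectrum, by showing that the multipoles of $G^\ell e_0$ become small as $\ell$ grows.

\begin{proposition}\label{noac}
Almost surely, $\Im G(0,0;E+i0)=0$ for almost every $E\in I$.
\end{proposition}

For $\ell\ge1$, and with $\Delta$ the lattice Laplacian, put
\[
K_\ell=(1-\ell^2\Delta)^{-d},\quad w_\ell(x)=(1+|x|/\ell)^d,\quad D_\ell=w_\ell K_\ell,\quad\psi_\ell=G^\ell e_0,\quad q_\ell=\|D_\ell\psi_\ell\| .
\]
The variable $q_\ell$ measures the size of these multipoles.

\begin{lemma}\label{charge}
For every $\epsilon>0$ there is $\ell$ such that $\PP(q_\ell>\epsilon)\le\frac12$ for all $E\in I$ and $\eta>0$.
\end{lemma}

\begin{proof}
Plancherel's theorem gives $\|w_\ell K_\ell e_0\|\le C\ell^{-d/2}$. Since $w_\ell(x)\le w_\ell(y)w_\ell(x-y)$, it follows that
\begin{equation}\label{De}
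\|D_\ell e_y\|\le C\ell^{-d/2}w_\ell(y),\qquad\hs{D_\ell1_{\{|x|\le r\ell\}}}\le Cr^{3d/2}\quad(r\ge1).
\end{equation}
Let $B$ be deterministic, with range supported in $\{|x|\le r\ell\}$. Split $\Z^d$ into $\{|x|\le4r\ell\}$ and the dyadic shells outside it. Using \eqref{HS} on the first set and \eqref{dec} on the shells, we get
\begin{equation}\label{DGB}
\E\hs{D_\ell G^\ell B}^s\le C\delta^{-s/2}r^C\hs B^s .
\end{equation}
Let $\zeta=D_\ell\psi_\ell$. By \eqref{HS}, \eqref{dec} and the rapid decay of the kernel of $K_\ell$, uniformly in $z$,
\begin{equation}\label{rapid}
\E|\psi_\ell(y)|^s+\E|\zeta(y)|^s\le C_{\ell,N}(1+|y|)^{-N}\qquad\text{for every }N .
\end{equation}

For $L>\ell$ the resolvent identity reads
\[
\psi_L=\psi_\ell-G^LB\zeta,\qquad B=(T^L-T^\ell)K_\ell^{-1}w_\ell^{-1}.
\]
The kernel of $B$ vanishes at distances larger than $L+d$. By \eqref{sym}, $\hs B^2\le C\ell^{-d}\sum_xw_\ell(x)^{-2}\le C$, uniformly in $\ell$ and $L$. Hence $q_L\le Xq_\ell+\mathcal R$, where
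\[
X=\hs{D_LG^LB1_{\{|y|\le L\}}},\qquad\mathcal R=\|D_L\psi_\ell\|+\sum_{|y|>L}|\zeta(y)|\,\|D_LG^LBe_y\| .
\]
By \eqref{DGB}, $\E X^s\le\frac18$ if $\delta_*$ is large. By \eqref{De}--\eqref{rapid} and the Cauchy--Schwarz inequality, $\E\mathcal R^{s/2}\to0$ as $L\to\infty$ with $\ell$ fixed, uniformly in $z$.

We apply this along scales $1=\ell_0<\ell_1<\dots<\ell_k$ and obtain
\[
q_{\ell_k}\le X_k\cdots X_1\,q_1+\sum_{i=1}^kX_k\cdots X_{i+1}\mathcal R_i .
\]
H\"older's inequality gives $\E(X_k\cdots X_1)^{s/k}\le\frac18$, so $\PP(X_k\cdots X_1>2^{-k})\le\frac14$. The variables $q_1$ and $X_i$ are tight, uniformly in $z$ and in the scales. We fix $k$ so that the first term exceeds $\epsilon/2$ with probability at most $\frac38$. We then choose $\ell_1,\dots,\ell_k$ successively, so large that the sum exceeds $\epsilon/2$ with probability at most $\frac18$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{noac}]
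Let $B_\ell=W_\ell K_\ell^{-1}w_\ell^{-1}$. As above $\hs{B_\ell}\le C$, and $Ge_0=\psi_\ell-GB_\ell D_\ell\psi_\ell$. Therefore
\[
(\Im G(0,0))^{1/2}=\eta^{1/2}\|Ge_0\|\le\eta^{1/2}\|\psi_\ell\|+Yq_\ell,\qquad Y=\eta^{1/2}\hs{GB_\ell}.
\]
By \eqref{ward}, $\E Y^2\le C$. By \eqref{rapid}, $\eta^{1/2}\|\psi_\ell\|\to0$ in probability as $\eta\to0$. Take $\ell$ from Lemma \ref{charge}, let $\eta\to0$, and then let $\epsilon\to0$. We find, for almost every $E\in I$,
\begin{equation}\label{half}
\PP\big(\Im G(0,0;E+i0)>0\big)\le\tfrac12 .
\end{equation}

It remains to see that this probability is $0$ or $1$. The argument is that of Jak\v si\'c and Last \cite{JL}. Fix $x$ with $T(x)\ne0$. By \eqref{schur}, $\tau_x(iy)\to-T(x)$ as $y\to\infty$, so $\tau_x$ is not identically zero. For almost every $E$ the boundary value $\Sigma(E+i0)$ is therefore almost surely finite, with $\tau_x\ne0$. The denominator in \eqref{tau} is then almost surely nonzero, and $\Im G_2=G_2^*(\Im\Sigma)G_2$.

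The first column of $G_2$ is proportional to $(V_x-\Sigma_{xx},\tau_x)$. If $\Im\Sigma\ne0$, this vector lies in $\ker\Im\Sigma$ for at most one value of $V_x$. Up to null sets, the event in \eqref{half} thus equals $\{\Im\Sigma\ne0\}$, and by symmetry it equals $\{\Im G(x,x;E+i0)>0\}$. It is invariant under the shift by $x$, which is ergodic.
\end{proof}

We turn to the point spectrum.

\begin{proposition}\label{nopp}
Almost surely $H$ has no eigenvalue in $I$.
\end{proposition}

We argue by contradiction. Counting resonances, as in \cite{L2,AW}, shows that $\tau_x$ is summable in $x$ at localized energies. Jensen's inequality in a Privalov sawtooth domain shows that $\tau_x$ cannot be much smaller than $T(x)$. From here on, constants may also depend on $\rho$ and on the parameters chosen below, but not on $x$, $\eta$ or the scale $R$.

Let $J$ be a compact interval and $\kappa>0$, with $\rho\ge\kappa$ on the $\kappa$-neighbourhood of $J$. Given $L_1>0$, we call $(x,z)$ \emph{regular} if
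\[
\eta\le\tfrac\kappa8,\qquad\|\Im\Sigma(z)\|\le L_1\eta,\qquad|\tau_x(z)|\le\tfrac\kappa4,\qquad\dist(\Re\Sigma_{yy}(z),J)\le\tfrac\kappa4\quad(y=0,x).
\]
This event does not depend on $V_0,V_x$.

\begin{lemma}\label{res}
Let $\Phi_x=1_{\{(x,z)\text{ regular}\}}\,|\tau_x|^2/(\eta+|\tau_x|)$. Then $\E\,\Phi_x\le C\eta\,\E|G(0,x)|^2$.
\end{lemma}

\begin{proof}
Fix the potential outside $\{0,x\}$ so that $(x,z)$ is regular. Put $p=\eta+|\tau_x|$, $a=V_0-\Re\Sigma_{00}$ and $b=V_x-\Re\Sigma_{xx}$. The region
\[
p\le a\le2p,\qquad|b-(\Re\tau_x)^2/a|\le\eta
\]
has area $2p\eta$. In it, the joint density of $(V_0,V_x)$ is at least $\kappa^2$, and the denominator in \eqref{tau} has modulus at most $Cp\eta$. The conditional expectation of $|G(0,x)|^2$ is therefore at least $c|\tau_x|^2/(p\eta)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nopp}]
Suppose the statement is false. By stationarity, with positive probability the spectral measure of $e_0$ has an atom in $I$.

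\emph{Step 1: a closed set of localized energies.} We follow Simon and Wolff \cite{SW}. Write $G(0,0;z)=(V_0-\sigma(z))^{-1}$, where $\sigma$ does not depend on $V_0$. Let $O$ be the open set of points near which $\rho$ has a positive lower bound, so that $V_0\in O$ almost surely. Every atom in $I$ belongs to
\[
\mathcal P=\Big\{E\in I:\ \sup_{\eta>0}\eta^{-1}\Im\sigma(E+i\eta)<\infty,\ \ \sigma(E+i0)\in O\Big\},
\]
a set that does not depend on $V_0$. The spectral averaging formula says that the integral of the spectral measure of $e_0$ over $V_0\in\R$ is Lebesgue measure. Hence $\E|\mathcal P|>0$. If $E\in\mathcal P$ and $V_0\ne\sigma(E+i0)$, then $G(E+i\eta)e_0$ converges in $\ell^2$ as $\eta\to0$, and the limit does not vanish at the origin.

We can thus choose a compact interval $I'\subset I$, a number $L$, and $J,\kappa$ as above, then $\kappa'>0$ small in terms of $L$ and $\kappa$, and then $R_0$ large, with the following property. The set $F$ of all $E\in I'$ such that
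\[
\sup_{\eta>0}\|G(E+i\eta)e_0\|\le L,\quad|G(0,0;E)|\ge L^{-1},\quad\sigma(E)\in J,\quad\sup_{|x|\ge R_0}|G(0,x;E)|\le\kappa'
\]
satisfies $\E|F|>0$. The first condition defines a closed set, on which $E\mapsto G(E+i0)e_0$ is weakly continuous. So $F$ is closed.

Let $F^{(x)}$ be the set defined in the same way with $x$ as origin. For $|x|\ge R_0$ put $F_x=F\cap F^{(x)}$. By mixing,
\begin{equation}\label{mix}
\lim_{|x|\to\infty}\E|F_x|=\int\PP(E\in F)^2\,dE>0 .
\end{equation}
Let $E\in F_x$. If $\kappa'$ is small, then $\|G_2(E)^{-1}\|\le2L$, and $\Sigma(E)$ is within $\kappa/8$ of a diagonal matrix with entries in $J$. The identity $\Im G_2=G_2^*(\Im\Sigma)G_2$ gives $\|\int(u-E)^{-2}d\nu(u)\|\le8L^4$. By \eqref{schur} there is $L_1$ such that
\begin{equation}\label{cone}
\|\Im\Sigma(z)\|+\|\Sigma(z)-\Sigma(E)\|\le L_1\Im z\qquad\text{if }|\Re z-E|\le2\Im z .
\end{equation}
Consequently, for a small $\eta_0\le\frac14$, the pair $(x,z)$ is regular and $\Re z\in I$ whenever $\dist(\Re z,F_x)\le2\Im z\le4\eta_0$.

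\emph{Step 2: upper bounds.} By Lemma \ref{res} and \eqref{ward}, $\sum_x\E\,\Phi_x\le C$. Letting $\eta\to0$ and using Fatou's lemma, we get
\begin{equation}\label{sum}
\sum_{|x|\ge R_0}\E\int_{F_x}|\tau_x(E)|\,dE<\infty .
\end{equation}

Fix an open cone on which $|\Omega|\ge c$. For large $j$ put $R=2^j$. Let $\langle\cdot\rangle$ denote the expectation over $V$ together with the uniform average over the sites $x$ of the cone with $R<|x|\le2R$. Lemma \ref{res}, \eqref{ward} and \eqref{fine} give
\[
\langle\Phi_x\rangle\le CR^{-d}\min\{1,\ \eta^{-1}|\log\eta|^\gamma R^{-d}\}.
\]
On the regular event $|\tau_x|\le\Phi_x+(\eta\Phi_x)^{1/2}$. The function $f(z)=R^d\tau_x(z)/(z+i)^2$ therefore satisfies, for $E\in I$ and $\eta\le2\eta_0$,
\begin{equation}\label{up1}
\big\langle|f(z)|\,1_{\{(x,z)\text{ regular}\}}\big\rangle\le
\begin{cases}C|\log\eta|^\gamma&\text{in all cases},\\ C&\text{if }\eta\le R^{-d}.\end{cases}
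\end{equation}
For $\eta_0/2\le\eta\le2\eta_0$ and all $E\in\R$ we also have
\begin{equation}\label{up2}
\langle|f(z)|\rangle\le C .
\end{equation}
Indeed, $\tau_x$ does not depend on $V_0,V_x$, so we may restrict these two variables to a bounded set of positive probability. Then \eqref{schur} and \eqref{tau} give $|\tau_x|\le C(1+E^2)|G(0,x)|$, and \eqref{crude} applies.

\emph{Step 3: a lower bound at one point.} By \eqref{mix} there is $c_0>0$ such that, for large $j$, $|F_x|\ge c_0$ with $\langle\cdot\rangle$-probability at least $c_0$. Let $y\ge2$ be large and $g=(V-iy)^{-1}$, so that $G(iy)=\sum_{n\ge0}(-gT)^ng$. The operator $(gT^{R/n})^ng$ has range less than $R$. Replacing the factors $T$ by $T^{R/n}$ one at a time, we get from \eqref{prod}
\[
N_R\big((gT)^ng\big)\le nC^ny^{-n-1}(n/R)^{d/2}.
\]
Hence $\langle|G(0,x;iy)+g_0T(x)g_x|^2\rangle\le Cy^{-6}R^{-2d}$. Moreover $|g_0T(x)g_x|\ge cy^{-2}R^{-d}$ if $|V_0|,|V_x|\le y$, and $|\tau_x(iy)|\ge y^2|G(0,x;iy)|$ by \eqref{tau}. We can thus fix $y$ so that, for all large $j$,
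\begin{equation}\label{base}
|F_x|\ge c_0\quad\text{and}\quad|f(iy)|\ge c\qquad\text{with $\langle\cdot\rangle$-probability at least }c_0/2 .
\end{equation}

\emph{Step 4: the sawtooth domain.} Define
\[
h(E)=\min\big\{\eta_0,\ \max\{\dist(E,F_x),R^{-2d}\}\big\},\qquad\mathcal D=\{E+i\eta:\ \eta>h(E)\},
\]
and let $\omega$ be the harmonic measure of $\mathcal D$ with pole $iy$. The boundary consists of the top, where $h=\eta_0$, the bottom, where $h=R^{-2d}$, and the walls. Let $\Gamma_m$ be the part of the walls where $2^{-m-1}<h\le2^{-m}$. Only $1\le m\le2dj$ occurs. Comparison with the upper half plane shows that
\begin{equation}\label{disc}
\omega\big(\{|z-E|\le r\}\big)\le\frac{Cr}{1+E^2},\qquad E\in\R,\quad r\le1 .
\end{equation}

At each boundary point $z$, bound the subharmonic function $|f|$ by its average over the disc of radius $\frac14\Im z$ about $z$. For $z$ on the walls or on the bottom, this disc consists of regular points, by Step 1. Fubini's theorem, \eqref{disc}, \eqref{up1} and \eqref{up2} then give
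\[
\Big\langle\int_{\Gamma_m}|f|\,d\omega\Big\rangle\le Cm^\gamma,\qquad\Big\langle\int_{\text{top}\,\cup\,\text{bottom}}|f|\,d\omega\Big\rangle\le C .
\]
On $\Gamma_m$ we use $\log^+|f|\le m^{-\gamma-2}|f|+(\gamma+2)\log m$. For every fixed $m_0\ge2$ this yields
\begin{equation}\label{logplus}
\Big\langle\int\log^+|f|\,d\omega\Big\rangle\le C\log m_0+C\log j\,\Big\langle\sum_{m\ge m_0}\omega(\Gamma_m)\Big\rangle .
\end{equation}

The walls with $m\ge m_0$ lie above the set $U(F_x)$, where $U(A)=\{E:0<\dist(E,A)\le2^{-m_0}\}$. Each component of $U(F_x)$ is an interval with an endpoint in $F_x$. Thus \eqref{disc} gives $\sum_{m\ge m_0}\omega(\Gamma_m)\le C|U(F_x)|$. Also $U(F_x)\subset U(F)\cup U(F^{(x)})$. The last average in \eqref{logplus} is therefore at most $C\,\E|U(F)|$. This does not depend on $j$, and it tends to zero as $m_0\to\infty$ because $F$ is closed. We conclude that
\begin{equation}\label{small}
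\Big\langle\int\log^+|f|\,d\omega\Big\rangle=o(\log j),\qquad j\to\infty .
\end{equation}

\emph{Step 5: conclusion.} We use the theorem of Lavrentiev and Dahlberg \cite{D,GM} that harmonic measure on a Lipschitz graph is an $A_\infty$ weight with respect to arclength. We need the following consequence. For every $c_0>0$ there is $c_1=c_1(c_0,I',y)>0$ such that, for any $1$-Lipschitz function $h$ with values in $[0,1]$, the part of its graph above a subset of $I'$ of measure at least $c_0$ has harmonic measure at least $c_1$.

On the event \eqref{base} we thus have $\omega(F_x+iR^{-2d})\ge c_1$. The function $f$ is bounded and analytic in $\mathcal D$ and continuous up to the boundary. Hence $\log|f(iy)|\le\int\log|f|\,d\omega$, and on the same event
\[
\int\log^-|f|\,d\omega\le C+\int\log^+|f|\,d\omega .
\]
By \eqref{small}, for large $j$ the right side is at most $\frac14c_1\log j$ on a part of the event \eqref{base} of probability at least $c_0/4$. There, $|f|\ge j^{-1/2}$ on a subset of $F_x+iR^{-2d}$ of harmonic measure at least $c_1/2$. Since $\mathcal D\subset\{\Im z>R^{-2d}\}$, on the bottom $\omega$ is dominated by a constant times Lebesgue measure. The subset therefore has length at least $c$.

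By \eqref{cone}, $|\tau_x(E)-\tau_x(E+iR^{-2d})|\le L_1R^{-2d}$ for $E\in F_x$. It follows that, for all large $j$,
\[
\sum_{2^j<|x|\le2^{j+1}}\E\int_{F_x}|\tau_x(E)|\,dE\ge c\,j^{-1/2}.
\]
This contradicts \eqref{sum}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{noac} and stationarity, almost surely the spectral measure of every $e_x$ is singular in $I$. By Proposition \ref{nopp}, none of these measures has an atom in $I$.
\end{proof}

\end{document}
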